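\documentclass[a4paper,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theo}{Theorem}[section]
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}

\def\Z{{\mathbb{Z}}}
\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\def\pt{{\mathrm{pt}}}
\def\Id{{\mathrm{Id}}}
\def\tr{{\mathrm{tr}\,}}

\begin{document}

\title{Linking numbers and disjoint Lagrangian spheres\\ in dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\renewcommand{\thefootnote}{}
\footnotetext{Keywords: Lagrangian spheres, Gromov-Witten invariants, linking numbers, del Pezzo threefolds.}
\footnotetext{AMS Classification: 53D12, 53D45, 14J45.}}

{\bf Abstract:}

Let $X$ be a del Pezzo threefold of degree $d \leq 5$, equipped with its monotone symplectic form.
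We prove that the largest number of pairwise disjoint Lagrangian spheres in $X$ is $28$, $16$, $10$, $6$ or $3$
according as $d = 1$, $2$, $3$, $4$ or $5$. This is the largest number of nodes that $X$ can acquire in an algebraic
degeneration. In particular, the cubic threefold contains ten disjoint Lagrangian spheres and does not contain eleven.
The proof counts pseudo-holomorphic lines and conics in the complement of the spheres, weighted by the
exponential of their linking numbers with the spheres.

\section*{Introduction}

Open Gromov-Witten theory attaches numbers to a Lagrangian submanifold $L$ of a closed symplectic manifold by
counting pseudo-holomorphic curves. In dimension six, such counts are made invariant by means of linking numbers.
Welschinger \cite{Wel} weights disconnected discs by the linking numbers of their boundaries in $L$.
X. Chen \cite{Chen} identified his invariants with those of Solomon and Tukachinsky \cite{SolT}. When no incidence
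condition lies in $L$, she adds to the count the closed spheres, weighted by their linking number with $L$ itself,
which compensates a wall-crossing studied by Fukaya \cite{Fuk}. In the Calabi-Yau case, Ekholm and Shende
\cite{ES} count curves of all genera in the skein module of $L$, see also \cite{SZ}.
Now that these counts exist, one would like to know what they forbid. The simplest Lagrangians covered by
\cite{Wel} are the disjoint unions of spheres, and they already raise a basic question.
How many components can such a Lagrangian have?

When a projective manifold degenerates to a variety with $N$ nodes, the vanishing cycles are $N$ disjoint
Lagrangian spheres. Our question is thus the symplectic counterpart of the classical problem of the maximal
number of nodes. It has been a recurrent theme since the work of Smith, Thomas and Yau on conifold transitions, see
\cite{STY}, \cite{ST}, \cite{Smi}. In dimension four, disjoint Lagrangian spheres are independent in homology.
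In dimension six they are not, and their homology classes give no bound at all.
Seidel \cite{Sei} obtained bounds in exact manifolds carrying a dilation, and Y. Li \cite{Li} extended the method
to cyclic dilations. In the closed case, Mak and Ruddat \cite{MR} constructed hundreds of disjoint Lagrangian
rational homology spheres in a mirror quintic. Recently Keating, Smith and Wemyss produced a closed symplectic
six-manifold with infinitely many disjoint Lagrangian spheres, using irrational fluxes, see Proposition 6.11 of
\cite{KSW}. So no bound holds in general. As far as we know, none was available even for the cubic threefold.

We answer the question for the del Pezzo threefolds of degree $d \leq 5$, that is, for all Fano threefolds of index
two with $b_2 = 1$. We prove that the homology classes of disjoint Lagrangian spheres satisfy at most $8-d$
independent linear relations. It follows that there are at most
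$$28, \; 16, \; 10, \; 6, \; 3$$
such spheres for $d = 1, 2, 3, 4, 5$ respectively, see Theorem \ref{theomain}. These bounds are sharp. They are the
numbers of nodes of the most singular nodal del Pezzo threefolds \cite{Pro}, among which are Segre's cubic and the
double solid branched over Kummer's quartic. Hence, for these manifolds, symplectic topology allows exactly as many
disjoint spheres as algebraic geometry allows nodes. No assumption is made on the origin of the spheres.
We obtain no bound for Fano threefolds of index one, nor for Calabi-Yau threefolds.

The proof goes as follows. Let $R$ be the space of relations $\sum t_i [L_i] = 0$ between the spheres
$L_1, \dots, L_N$. Every $t \in R$ defines a linking number for the closed curves of the complement. We count lines
and conics with the exponential of this number as a weight, and get functions on $R$. Their first derivatives at the
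origin are counts of the kind considered by Chen. Large $N$ duality \cite{GV}, \cite{ES} suggests that the higher
derivatives count planar surfaces with several boundary components on the spheres, but we do not need this
interpretation. Our functions are Gromov-Witten invariants of a conifold transition of $X$, so they satisfy the
associativity equations. When $d \leq 3$, these equations force the $N$ quadratic forms $t_i^2$ to span nearly all
the quadratic forms on $R$. So $N$ grows quadratically with $\dim R$. But $N \leq \dim R + b_3 (X)/2$, and the two
inequalities together give the exact bound. The degrees four and five require separate arguments, based on the same
equations.

Several ideas come from earlier work. The comparison of Gromov-Witten invariants across a conifold transition is due
to A.-M. Li and Ruan \cite{LR}, and the pole of the quantum product at $t=0$ was studied by Iritani and Xiao
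\cite{IX}. Corti and Smith \cite{CS} constrained vanishing cycles by applying Mori theory \cite{Mori} to a conifold
transition, and our argument in degree five imitates the classification of extremal rays. The last step in degree one
is the classical lower bound for spherical designs \cite{DGS}. The last step in degree four is in the spirit of
Beauville's use of binary codes for nodal surfaces \cite{Bea80}.

The paper has three sections. In the first one, we define the weighted counts and derive their equations, see
Proposition \ref{propeq}. In the second one, we expand these equations at the origin and deduce the key Lemma
\ref{lemmakey} on quadratic forms. In the third one, we state and prove the theorem.

\section{Pseudo-holomorphic curves in the complement of Lagrangian spheres}

\subsection{Del Pezzo threefolds}
\label{subsecdp}

A del Pezzo threefold is a smooth projective threefold $X$ such that $c_1 (X) = 2H$ for an ample class $H$.
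Its degree is $d = H^3$. For every $d \in \{1, \dots, 5\}$ there is one deformation family, see \cite{IP}.
These are the sextics in $\C P(1,1,1,2,3)$, the double covers of $\C P^3$ branched over a quartic, the cubics in
$\C P^4$, the intersections of two quadrics in $\C P^5$ and the linear sections of the Grassmannian $Gr(2,5)$.
The manifold $X$ is simply connected, $H^2 (X ; \Z) = \Z H$, and $H_3 (X ; \Z)$ is free of even rank $2h$.
We equip $X$ with a K\"ahler form $\omega$ of class $H$. By Moser's theorem, $(X, \omega)$ depends only on $d$.

Denote by $l \in H_2 (X ; \Z)$ the class such that $H \cdot l = 1$. We need three genus zero Gromov-Witten
invariants of $X$ and two constants derived from them:
$$n_0 = \langle \pt \rangle_l , \quad a_0 = \langle l , l \rangle_l , \quad p_0 = \langle \pt , \pt \rangle_{2l} ,
\quad \kappa = n_0 / d , \quad \chi = 2 p_0 - \kappa n_0 .$$
Their values are the following, see \cite{Bea95}, \cite{Prz}, \cite{BM}, \cite{Gol}, and see \cite{Sie} for the
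equality of algebraic and symplectic invariants.
$$\begin{array}{c|cccccc}
d & h & n_0 & a_0 & p_0 & \kappa & \chi \\ \hline
1 & 21 & 60 & 312 & 1800 & 60 & 0 \\
2 & 10 & 12 & 20 & 36 & 6 & 0 \\
3 & 5 & 6 & 5 & 6 & 2 & 0 \\
4 & 2 & 4 & 2 & 2 & 1 & 0 \\
5 & 0 & 3 & 1 & 1 & 3/5 & 1/5
\end{array}$$
They can be read from the quantum differential operator of $X$, which is
$$\theta^4 - Q \big( (2n_0 + d a_0) \, \theta (\theta + 1) + n_0 \big) - d \chi Q^2 , \qquad \theta = Q \partial_Q .$$

\subsection{Relations and linking numbers}
\label{subsecrel}

Let $L_1, \dots, L_N$ be pairwise disjoint oriented Lagrangian spheres of $X$, and let $L$ be their union. We set
$$R = \Big\{ t \in \R^N \; \Big\vert \; \sum_i t_i [L_i] = 0 \in H_3 (X ; \R) \Big\} , \qquad
R_\Z = R \cap \Z^N , \qquad \delta = \dim R .$$
The classes $[L_i]$ span an isotropic subspace for the intersection form of $H_3 (X ; \R)$, and this subspace has
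dimension $N - \delta$. Hence
\begin{equation}
\label{eqiso}
N \leq \delta + h .
\end{equation}

{\em Until the end of \S \ref{secexp}, we assume that $N \geq 1$ and that no coordinate $t_i$ vanishes identically on
$R$.} We orient the spheres so that $R$ contains a vector $\tau$ with positive coordinates.

We recall the conifold transition from \S 2 of \cite{STY}. A punctured neighbourhood of $L_i$ is symplectomorphic to
a punctured neighbourhood of the vertex in the cone $\{ \sum z_j^2 = 0 \} \subset \C^4$. Replacing each vertex by a
small resolution gives a closed manifold $Y$. It contains disjoint two-spheres $C_i$ with normal bundle
${\cal O} (-1)^{\oplus 2}$, and $Y \setminus \bigcup C_i = X \setminus L$. We choose the resolutions so that $C_i$ is
homologous to the positive meridian sphere of $L_i$. The form $\omega$ extends to a closed form $\omega_0$ on $Y$,
which degenerates only along the $C_i$.

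Let $U$ be a small neighbourhood of $L$. Let $J$ be an $\omega$-compatible almost-complex structure on
$X \setminus L$ which agrees on $U \setminus L$ with the complex structure of the cones. It extends to $Y$. By the
proof of Theorem 2.9 of \cite{STY}, there is a closed form $\sigma$ on $Y$, with periods $\tau_i$ on the $C_i$, such
that $\omega_0 + s \sigma$ is symplectic and tames $J$ for every small $s > 0$. The Gromov-Witten invariants of $Y$
refer to these forms. Every symplectic six-manifold is semipositive, so the theory of \cite{RT}, \cite{McDSal}
applies.

Since the $C_i$ have codimension four, $H^2 (Y ; \Z) = H^2 (X \setminus L ; \Z)$. We still denote by $H$ the class of
$\omega_0$. Then $c_1 (Y) = 2H$, $H^3 = d$ and $H \cdot C_i = 0$. The exact sequence of the pair
$(X , X \setminus L)$ reads
$$0 \to \Z H \to H^2 (Y ; \Z) \to R_\Z \to 0 ,$$
where the map to $R_\Z$ is $\alpha \mapsto (\alpha \cdot C_i)_i$. We identify $R$ with
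$\{ D \in H^2 (Y ; \R) \; \vert \; D H^2 = 0 \}$, so that $H^2 (Y ; \R) = \R H \oplus R$. With this identification,
\begin{equation}
\label{eqint}
\text{for every } D \in R_\Z , \text{ there is an integer } k \text{ such that } D + \tfrac{k}{d} H \text{ is an
integral class.}
\end{equation}
If $t \in R$ and $B$ is a two-cycle of $X \setminus L$, then $t \cdot B$ is the intersection number of $B$ with a
suitable real four-chain bounded by $\sum t_i L_i$. We call it the linking number of $B$ with $t$.

Dually, $H^4 (Y ; \R) = H_2 (Y ; \R) = \R H^\vee \oplus R^*$, where $H^\vee = H^2 / d$. The class $C_i$ is the linear
form $D \mapsto D_i$ on $R$. The space $R$ carries two symmetric bilinear forms,
$$x (D , D') = H D D' \qquad \text{and} \qquad G (D , D') = \sum_i D_i D'_i .$$
The second one is positive definite. Bilinear forms on $R$ are also viewed as maps $R \to R^*$. From now on, homology
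classes of $Y$ are taken modulo torsion, and $H \cdot B$ is called the degree of $B$.

\subsection{Moduli spaces of lines and conics}

\begin{prop}
\label{propcount}
The genus zero Gromov-Witten invariants of $Y$ have the following properties.

1) They vanish in negative degree. In degree zero, for all $\alpha, \beta, \gamma \in H^2 (Y ; \R)$,
$$\sum_{H \cdot B = 0} \langle \alpha , \beta , \gamma \rangle_B \, q^B = \alpha \beta \gamma +
\sum_i (\alpha \cdot C_i) (\beta \cdot C_i) (\gamma \cdot C_i) \frac{q^{C_i}}{1 - q^{C_i}} .$$

2) Let $\Gamma , \Gamma' \in H_2 (Y ; \Z)$. The invariants $\langle \pt \rangle_B$ and
$\langle \Gamma , \Gamma' \rangle_B$ in degree one, and $\langle \pt , \pt \rangle_B$ in degree two, are integers which
vanish for all but finitely many $B$. Their sums over $B$ are $n_0$, $a_0 (H \cdot \Gamma) (H \cdot \Gamma')$ and $p_0$
respectively.
\end{prop}

{\bf Proof:}

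The form $\omega_0$ is positive on the $J$-complex lines outside the $C_i$. Hence a non-constant $J$-holomorphic
sphere either covers some $C_i$ or has positive integral degree. Near $C_i$ the structure $J$ is integrable and the
normal bundle is ${\cal O} (-1)^{\oplus 2}$. By the formula of Aspinwall and Morrison \cite{AM}, proved in
\cite{Voi}, the covers of $C_i$ of any given positive degree contribute
$(\alpha \cdot C_i) (\beta \cdot C_i) (\gamma \cdot C_i)$ to the three-point invariant. This proves 1).

To prove 2), represent $\Gamma , \Gamma'$ by disjoint oriented surfaces of $X \setminus L$, and choose distinct points
$z , z'$ of $X \setminus L$. Shrink $U$ so that its closure misses all of them. We call line (resp. conic) a simple
$J$-holomorphic sphere of $Y$ of degree one (resp. two). We consider three incidence problems: lines through $z$,
lines meeting $\Gamma$ and $\Gamma'$, and conics through $z$ and $z'$.

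All these curves have injective points outside the closure of $U$, where $J$ may be perturbed. So the transversality
results of \cite{McDSal} apply to them. Lines depend on four real parameters and conics on eight. Passing through a
point costs four parameters, and meeting a surface costs two. Thus, for generic $J$:
\begin{itemize}
\item the solutions of the three problems, as well as the lines through $z'$, are regular, isolated and disjoint from
the $C_i$;
\item no line contains both $z$ and $z'$, and no line through $z$ meets a line through $z'$.
\end{itemize}
Fix one of the problems and denote by ${\cal S}$ its set of solutions. Consider a finite collection of non-constant
$J$-holomorphic spheres, none of which covers a $C_i$. Assume that it has the required total degree and that its union
satisfies the incidence conditions. By the above, the collection is of one of two types:
\begin{itemize}
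\item[(a)] a single element of ${\cal S}$;
\item[(b)] two lines, disjoint from each other and from the $C_i$.
\end{itemize}
Apply this to the components of positive degree of a stable map to $Y$ which satisfies the incidence conditions.
The map is connected, so (b) does not occur and no component covers a $C_i$. Hence the invariant of $Y$ in class $B$ is
the signed number of elements of ${\cal S}$ in this class.

We now compare with $X$. Let $U_k$ be the neighbourhood of $L$ corresponding to the part $\{ \sum |z_j|^2 \leq 1/k \}$
of the cones, $k \gg 1$. Let $J_k$ be equal to $J$ outside $U_k$, and inside $U_k$ to a rescaled copy of a fixed
compatible structure. This sequence stretches the neck around $L$. Let $u_k$ be $J_k$-holomorphic stable maps of genus
zero to $X$, of the required degree, which satisfy the incidence conditions. By the compactness theorem of symplectic
field theory \cite{BEHWZ}, \cite{CM}, a subsequence converges to a connected building. Its top level consists of
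punctured $J$-holomorphic spheres in $X \setminus L$, whose total area is the area of $u_k$. Near a puncture, such a
curve is a holomorphic map to $\C^4$ which tends to the vertex of a cone. It therefore extends to a sphere of $Y$ which
sends the puncture to some $C_i$. The extended top level is of type (a) or (b), so it has no puncture. By
connectedness, the whole building is an element of ${\cal S}$. Since this element is isolated and lies outside $U_k$
for large $k$, the subsequence is eventually equal to it.

Conversely, each element of ${\cal S}$ is $J_k$-holomorphic for all large $k$. The previous argument thus shows that
${\cal S}$ is finite. It also shows that, for large $k$, ${\cal S}$ is exactly the set of $J_k$-holomorphic stable maps
satisfying the incidence conditions. Its signed cardinality is then the corresponding invariant of $X$. Finally, the
class of $\Gamma$ in $X$ is $(H \cdot \Gamma) l$, and likewise for $\Gamma'$. $\square$

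\subsection{The associativity equations}

\begin{defi}
For $t \in R$, we set
$$n(t) = \sum_{H \cdot B = 1} n_B \, e^{t \cdot B} , \qquad m(t) = \sum_{H \cdot B = 1} m_B \, e^{t \cdot B} , \qquad
p(t) = \sum_{H \cdot B = 2} \langle \pt , \pt \rangle_B \, e^{t \cdot B} .$$
Here $n_B = \langle \pt \rangle_B$, and $m_B : H_2 (Y ; \R) \to H^2 (Y ; \R)$ is the symmetric map such that
$m_B (\Gamma) \cdot \Gamma' = \langle \Gamma , \Gamma' \rangle_B$.
\end{defi}

These sums are finite by Proposition \ref{propcount}. We decompose $m$ by writing
$$m (H^\vee) = a H + b , \qquad m (\xi) = \xi (b) H + M \xi \quad \text{for } \xi \in R^* ,$$
where $a(t) \in \R$, $b(t) \in R$, and $M(t) : R^* \to R$ is symmetric. The same proposition gives
\begin{equation}
\label{eqinit}
n(0) = n_0 , \qquad a(0) = a_0 , \qquad p(0) = p_0 , \qquad b(0) = 0 , \qquad M(0) = 0 .
\end{equation}
For $\alpha \in H^2 (Y ; \R)$, denote by $\partial_\alpha$ the operator which multiplies the term of class $B$ by
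$\alpha \cdot B$. For $D \in R$, it is the derivative in the direction $D$. The operator $\partial_H$ fixes $n$ and
$m$. We write $\partial n \in R^*$ for the differential of $n$.

Substitute $q^B = e^{t \cdot B}$ in the right hand side of Proposition \ref{propcount}.1, and restrict it to $R$.
Since $e^s / (1 - e^s) = - \frac{1}{2} - \frac{1}{2} \coth (s/2)$, we get the trilinear form
\begin{equation}
\label{eqPhi}
\Phi (D , D' , D'') = y (D , D' , D'') - \frac{1}{2} \sum_i \coth (t_i / 2) \, D_i D'_i D''_i ,
\end{equation}
where $y$ is a symmetric trilinear form which does not depend on $t$. The degree zero part of the quantum product of
two classes of $H^2 (Y ; \R)$ is denoted by $\circ$. It is given by
$$H \circ H = d H^\vee , \qquad H \circ D = xD , \qquad D \circ D' = x(D , D') H^\vee + \Phi (D , D') ,$$
where $\Phi (D , D') = \Phi (D , D' , \cdot) \in R^*$.

\begin{prop}
\label{propeq}
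The expression
$$S (\alpha , \beta , \gamma) = (\partial_\alpha \partial_\beta n) \, \gamma + (\partial_\gamma m) (\alpha \circ \beta)$$
is symmetric in $\alpha , \beta , \gamma \in H^2 (Y ; \R)$. Moreover, for all $D , D' \in R$,
\begin{eqnarray}
\partial_D n + x (D , b) & = & d \, \partial_D a , \label{E1} \\
M x D & = & n D + d \, \partial_D b , \label{E2} \\
\partial_D \partial_{D'} n + a \, x (D , D') + \Phi (D , D' , b) & = & x (D , \partial_{D'} b) , \label{E3} \\
x (D , D') \, b + M \Phi (D , D') & = & (\partial_D n) D' + (\partial_{D'} M) x D , \label{E4} \\
2 p D + n \, \partial_D b + (\partial_D M) \partial n & = & (\partial_D n) \, b + M (\partial_D \partial n) . \label{E5}
\end{eqnarray}
\end{prop}

{\bf Proof:}

We use the associativity of the small quantum product $*$ of $Y$. The identities below involve finite sums and the
series $q^{C_i} / (1 - q^{C_i})$. After multiplication by $\prod_i (1 - q^{C_i})$ they become identities between
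Laurent polynomials. We may thus substitute $q^B = Q^{H \cdot B} e^{t \cdot B}$, provided that no $t_i$ vanishes.

Let $\alpha , \beta \in H^2 (Y ; \R)$ and $\Gamma \in H^4 (Y ; \R)$. Since $c_1 (Y) = 2H$, the dimension and divisor
axioms give
$$\alpha * \beta = \alpha \circ \beta + Q \, (\partial_\alpha \partial_\beta n) \, 1 , \qquad
\alpha * \Gamma = (\alpha \cdot \Gamma) \, \pt + Q \, (\partial_\alpha m) (\Gamma) .$$
They also show that the coefficient of $1$ in $H * \pt$ is $2 p Q^2$. So the component of $(\alpha * \beta) * \gamma$
in $H^2 (Y ; \R)$ is $Q \, S (\alpha , \beta , \gamma)$, and $S$ is symmetric.

Equations (\ref{E1}) and (\ref{E2}) are the components of $S (H , D , H) = S (H , H , D)$ along $H$ and $R$.
Equations (\ref{E3}) and (\ref{E4}) are the components of $S (D , D' , H) = S (D , H , D')$.

Finally, let $\xi \in R^*$. We have $H * \xi = Q (\xi (b) H + M \xi)$ and
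$D * \xi = \xi (D) \, \pt + Q (\xi (\partial_D b) H + (\partial_D M) \xi)$. The coefficients of $Q^2 \, 1$ in
$H * (D * \xi) = D * (H * \xi)$ give
$$2 p \, \xi (D) + n \, \xi (\partial_D b) + \partial n \big( (\partial_D M) \xi \big) =
\xi (b) \, \partial_D n + (\partial_D \partial n) (M \xi) .$$
Since $M$ is symmetric, this is (\ref{E5}). $\square$

\section{Moments of the linking numbers and quadratic forms}
\label{secexp}

For an analytic function $f$ on $R$, we denote by $f^{(k)}$ the homogeneous part of degree $k$ of its Taylor series at
the origin. We denote by $E$ the Euler operator, so that $E f^{(k)} = k f^{(k)}$. We set
$$\ell = n^{(1)} \in R^* , \qquad \Theta (D , D') = \partial_D \partial_{D'} n (0) , \qquad
Z = G + 2x , \qquad K = a_0 x + \kappa G .$$
If $v \in R$ and $\xi \in R^*$, then $v \otimes \xi$ is the map $D \mapsto \xi (D) v$. Likewise $t \otimes t$ is the
map $\xi \mapsto \xi (t) t$.

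\subsection{Moments of order one and two}

The poles of $\Phi$ disappear when one of its arguments is $t$ itself. Indeed, set $\Phi_t = \Phi (t , \cdot , \cdot)$
and $y_t = y (t , \cdot , \cdot)$. Since $\frac{1}{2} \coth (s/2) = \frac{1}{s} + \frac{s}{12} + O(s^3)$,
\begin{equation}
\label{eqPhit}
\Phi_t = - G + y_t - \frac{1}{12} \sum_i t_i^2 \, C_i \otimes C_i + O (|t|^4) .
\end{equation}
Taking $D' = t$ in (\ref{E3}) and (\ref{E4}), we get two identities between functions analytic at the origin:
\begin{eqnarray}
E \, \partial_D n + a \, x (D , t) + \Phi_t (D , b) & = & x (D , E b) , \label{E3t} \\
M \Phi_t - (E M) x & = & t \otimes \partial n - b \otimes x t . \label{E4t}
\end{eqnarray}

\begin{lemma}
\label{lemmalow}
For every $d \leq 5$, we have $b^{(1)} = - \kappa t$ and
\begin{gather}
\Theta = - (a_0 + \kappa) x - \kappa G , \label{eqTheta} \\
M^{(1)} (G + x) = - t \otimes \ell , \qquad M^{(1)} \ell = - \chi t , \qquad
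\chi (G + x) = \ell \otimes \ell , \label{eqM1} \\
M^{(2)} Z = t \otimes K t + M^{(1)} y_t . \label{eqM2}
\end{gather}
Moreover,
\begin{equation}
\label{eqsym}
(\partial_{D'} M^{(2)}) x D - \Theta (t , D') D \quad \text{is symmetric in } D \text{ and } D' .
\end{equation}
\end{lemma}

{\bf Proof:}

We use (\ref{eqinit}) throughout. At $t = 0$, (\ref{E2}) gives $b^{(1)} = - \kappa t$. The part of degree one of
(\ref{E3t}) then reads $\Theta (t , D) + a_0 x (t , D) + \kappa G (t , D) = - \kappa x (t , D)$, which is
(\ref{eqTheta}).

The first equality of (\ref{eqM1}) is the part of degree one of (\ref{E4t}). The second one is (\ref{E5}) at $t = 0$.
The third one follows by applying $\ell$ to the first one, since $M^{(1)}$ is symmetric.

The part of degree two of (\ref{E4t}) reads
$- M^{(2)} (G + 2x) + M^{(1)} y_t = t \otimes (\Theta + \kappa x) t$. By (\ref{eqTheta}), $\Theta + \kappa x = - K$, which
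gives (\ref{eqM2}). Finally, differentiating (\ref{E2}) shows that
$(\partial_{D'} M) x D - (\partial_{D'} n) D = d \, \partial_D \partial_{D'} b$. The part of degree one of this
identity gives (\ref{eqsym}). $\square$

\begin{lemma}
\label{lemmavanish}
If $d \leq 4$ and $\delta \geq 2$, then $\ell$, $a^{(1)}$, $M^{(1)}$ and $b^{(2)}$ vanish.
\end{lemma}

{\bf Proof:}

Here $\chi = 0$, so $\ell = 0$ and $M^{(1)} G = - M^{(1)} x$ by (\ref{eqM1}). Then $a^{(1)} = 0$ by (\ref{E1}), and
$M^{(1)} \Theta = - a_0 M^{(1)} x$ by (\ref{eqTheta}). Set $\mu (t , D) = M^{(1)} (t) x D$. By (\ref{E2}),
$\mu (t , D) = d \, \partial_D b^{(2)} (t)$, so $\mu$ is symmetric. The part of degree one of (\ref{E5}) reads
$$2 p^{(1)} (t) D + \kappa \mu (t , D) - a_0 \mu (D , t) = - a_0 \mu (t , D) .$$
Thus $2 p^{(1)} (t) D = - \kappa \mu (t , D)$ is symmetric in $t$ and $D$. Since $\delta \geq 2$, this forces
$p^{(1)} = 0$ and then $\mu = 0$. So $b^{(2)} = 0$ and $M^{(1)} G = 0$, and $G$ is invertible. $\square$\\

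The next proposition is a Hodge index theorem for $Y$, although $Y$ is not assumed to be K\"ahler.

\begin{prop}
\label{prophodge}
Assume that $d \leq 3$ and $\delta \geq 2$. Then $G = - \epsilon x$, where $\epsilon \in \{ 6 , 6/5 \}$ if $d = 1$,
$\epsilon \in \{ 4 , 4/3 \}$ if $d = 2$ and $\epsilon \in \{ 3 , 3/2 \}$ if $d = 3$. Moreover, setting
$\nu = \kappa / (\epsilon - 1) \neq 0$, we have $M^{(2)} = \nu \, t \otimes t$ and $\Theta = - \nu x$.
\end{prop}

{\bf Proof:}

By (\ref{eqM2}) and Lemma \ref{lemmavanish}, $Z M^{(2)} Z = Z t \otimes K t$. The left hand side is symmetric, so
$$0 = Z t \wedge K t = (a_0 - 2 \kappa) \, G t \wedge x t .$$
For $d \leq 3$ we have $a_0 \neq 2 \kappa$. Every vector of $R$ is then an eigenvector of $G^{-1} x$, so
$x = - \lambda G$ for some $\lambda \in \R$.

Equation (\ref{eqM2}) becomes $(1 - 2 \lambda) M^{(2)} = (\kappa - a_0 \lambda) \, t \otimes t$. As
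$a_0 \neq 2 \kappa$, we have $\lambda \neq 1/2$. Hence $M^{(2)} = \nu \, t \otimes t$, where
$\nu (1 - 2 \lambda) = \kappa - a_0 \lambda$.

Now (\ref{eqsym}) says that $(\nu x + \Theta) (t , D) D'$ is symmetric in $D$ and $D'$. Since $\delta \geq 2$, we get
$\Theta = - \nu x$. By (\ref{eqTheta}), this means $\lambda \nu = (a_0 + \kappa) \lambda - \kappa$. Adding the two
relations on $\nu$ gives $\nu (1 - \lambda) = \kappa \lambda$. Eliminating $\nu$ then gives
$$\lambda (1 - \lambda) = \frac{\kappa}{a_0 + 2 \kappa} ,$$
which equals $5/36$, $3/16$ and $2/9$ for $d = 1$, $2$ and $3$. We set $\epsilon = 1 / \lambda$. $\square$

\subsection{Moments of order three and four}

Until the end of \S \ref{secexp}, we assume that $d \leq 3$ and $\delta \geq 2$. By Proposition \ref{prophodge}, $-x$ is
a scalar product on $R$. We denote it by $( \cdot , \cdot )$ and use it to identify $R^*$ with $R$, so that
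$x = - \Id$. The form $C_i$ becomes a vector $c_i$, with
$$t_i = (c_i , t) , \qquad \sum_i c_i \otimes c_i = \epsilon \, \Id .$$
By (\ref{E1}) and (\ref{E2}),
\begin{equation}
\label{eqgrad}
b = \nabla (n - d a) , \qquad M D = - n D - d \, \partial_D b .
\end{equation}
We know that $n^{(2)} = \frac{\nu}{2} |t|^2$ and $M^{(2)} = \nu \, t \otimes t$. It follows from (\ref{eqgrad}) that
$a^{(2)}$ is a constant multiple of $|t|^2$ and that $b^{(3)} = - \frac{\nu}{2d} |t|^2 t$.

\begin{lemma}
\label{lemmadesign}
If $\epsilon \neq 3$, then $y = 0$. If $\epsilon \notin \{ 3 , 4 \}$, then $\sum_i t_i^4$ is a positive constant
multiple of $|t|^4$.
\end{lemma}

{\bf Proof:}

Take $D = t$ in (\ref{E3t}). This gives $E (E - 1) n - a |t|^2 + \Phi_t (t , b) = - (t , E b)$. By (\ref{eqPhit}) and
Lemma \ref{lemmavanish}, the parts of degree three and four of this identity yield
$$n^{(3)} = \frac{\kappa}{6} \, y (t , t , t) , \qquad
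n^{(4)} = - \frac{\kappa}{144} \sum_i t_i^4 + \text{const} \cdot |t|^4 .$$
Equation (\ref{E4t}) now reads $M \Phi_t + E M = t \otimes \nabla n + b \otimes t$. Its part of degree three is
$$(3 - \epsilon) M^{(3)} = \Big( \frac{\kappa}{2} - \nu \Big) \, t \otimes y (t , t , \cdot) =
\frac{\nu (\epsilon - 3)}{2} \, t \otimes y (t , t , \cdot) ,$$
where we used $\kappa = \nu (\epsilon - 1)$. Assume that $\epsilon \neq 3$. Since $M^{(3)}$ is symmetric, the vector
$y (t , t , \cdot)$ is proportional to $t$ for every $t \neq 0$. So the odd function $y (t , t , t)$ is constant on the
unit sphere, which is connected. Hence $y = 0$.

The part of degree four of the same equation is then
$$(4 - \epsilon) M^{(4)} = \Big( \frac{\nu}{12} - \frac{\kappa}{36} \Big) \, t \otimes \sum_i t_i^3 c_i +
\text{const} \cdot |t|^2 \, t \otimes t , \qquad \text{with} \quad
\frac{\nu}{12} - \frac{\kappa}{36} = \frac{\nu (4 - \epsilon)}{36} .$$
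If moreover $\epsilon \neq 4$, the symmetry of $M^{(4)}$ shows that $\sum t_i^3 c_i$ is proportional to $t$. So
$\sum t_i^4$ is constant on the unit sphere. $\square$

\subsection{Quadratic forms vanishing on the meridians}

We come to the key lemma. Its proof uses the whole function $n$, and not only finitely many of its moments.

\begin{lemma}
\label{lemmakey}
Assume that $d \leq 3$ and $\delta \geq 2$. Then $N \geq \delta (\delta - 1) / 2$. If $\epsilon \neq 3$, then
$N \geq \delta (\delta - 1) / 2 + 1$. If $\epsilon \notin \{ 3 , 4 \}$, then $N \geq \delta (\delta + 1) / 2$.
\end{lemma}

{\bf Proof:}

Let ${\cal Q}$ be the space of symmetric endomorphisms $A$ of $R$ such that $(A c_i , c_i) = 0$ for all $i$. It is
defined by $N$ linear equations, so $N \geq \delta (\delta + 1) / 2 - \dim {\cal Q}$. It suffices to bound
$\dim {\cal Q}$ by $\delta$, $\delta - 1$ and $0$ in the three cases.

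Let $A \in {\cal Q}$. Since $\epsilon \, \tr A = \sum (A c_i , c_i)$, the trace of $A$ vanishes. Choose an orthonormal
basis $(v_j)$ of $R$, and set
$$\Delta_A = \sum_{j,k} A_{jk} \, \partial_{v_j} \partial_{v_k} , \qquad
w = \sum_{j,k} A_{jk} \, y (v_j , v_k , \cdot) \in R .$$
By (\ref{eqPhi}) and the definition of ${\cal Q}$, the vector $\sum A_{jk} \Phi (v_j , v_k)$ equals $w$ for every $t$.
Using (\ref{eqgrad}), we rewrite (\ref{E4}) as
$$M \Phi (D , D') = (D , D') \, b + (\partial_D n) D' + (\partial_{D'} n) D + d \, \partial_D \partial_{D'} b .$$
Contraction with $A$ gives $M w = 2 A \nabla n + d \Delta_A b$. Using (\ref{eqgrad}) again, we obtain
$$2 A \nabla n + n w = - d \, \nabla (\partial_w + \Delta_A) (n - d a) .$$
For a class $B$ of degree one, let $\bar{B} \in R$ be the vector such that $t \cdot B = (t , \bar{B})$. Distinct classes
give distinct vectors. The right hand side above is the gradient of a linear combination of the functions
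$e^{(t , \bar{B})}$. Comparing coefficients, we get
\begin{equation}
\label{eqeigen}
2 A \bar{B} + w \in \R \bar{B} \qquad \text{whenever } n_B \neq 0 .
\end{equation}

The vectors $\bar{B}$ with $n_B \neq 0$ span $R$ affinely. Indeed, assume that they all satisfy $(\bar{B} , v) = c$ for
some $v \in R$ and $c \in \R$. Then $c \, n_0 = \sum n_B (\bar{B} , v) = \ell (v) = 0$, so $c = 0$. Hence
$\nu |v|^2 = \Theta (v , v) = \sum n_B (\bar{B} , v)^2 = 0$, so $v = 0$.

Choose among these vectors an affine basis $\bar{B}_0 , \dots , \bar{B}_\delta$ of $R$. An affine map of $R$ is
determined by its values on this basis. So the affine maps which send each $\bar{B}_j$ into $\R \bar{B}_j$ form a vector
space of dimension at most $\delta + 1$. This space contains the identity, whose trace is not zero. The maps with
traceless linear part thus form a subspace of dimension at most $\delta$. By (\ref{eqeigen}), this subspace contains the
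map $v \mapsto 2 A v + w$ for every $A \in {\cal Q}$. Hence $\dim {\cal Q} \leq \delta$.

If $\epsilon \neq 3$, then $w = 0$ by Lemma \ref{lemmadesign}. By (\ref{eqeigen}), all the elements of ${\cal Q}$ are
diagonal in a fixed basis of $R$ chosen among the $\bar{B}$. They are traceless, so $\dim {\cal Q} \leq \delta - 1$.

If $\epsilon \notin \{ 3 , 4 \}$, then $\sum t_i^4 = \rho |t|^4$ with $\rho > 0$, by Lemma \ref{lemmadesign}. Apply
$\Delta_A$ to this identity. The left hand side gives $12 \sum t_i^2 (A c_i , c_i) = 0$, and the right hand side gives
$8 \rho (A t , t)$. So $A = 0$. $\square$

\section{Disjoint Lagrangian spheres in del Pezzo threefolds}

\subsection{Statement of the result}

\begin{theo}
\label{theomain}
Let $X$ be a del Pezzo threefold of degree $d \leq 5$, equipped with a K\"ahler form. Let $L_1 , \dots , L_N$ be
pairwise disjoint Lagrangian spheres of $X$. Then the space of linear relations between their classes in
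$H_3 (X ; \R)$ has dimension at most $8 - d$, and
$$N \leq \frac{1}{2} b_3 (X) + 8 - d .$$
The right hand side equals $28$, $16$, $10$, $6$ and $3$ for $d = 1$, $2$, $3$, $4$ and $5$. Both bounds are attained
for every $d$.
\end{theo}

\begin{cor}
A smooth cubic threefold contains ten pairwise disjoint Lagrangian spheres, and among any eleven Lagrangian spheres two
intersect. The same holds for the double cover of $\C P^3$ branched over a smooth quartic, with sixteen and seventeen
spheres. $\square$
\end{cor}

\subsection{Proof of Theorem \ref{theomain}}

Since $b_2 (X) = 1$, we may rescale the K\"ahler form so that its class is $H$. By (\ref{eqiso}), both bounds follow
from the inequality $\delta \leq 8 - d$, and we may assume that $\delta \geq 2$. Discard the spheres whose coordinate
$t_i$ vanishes identically on $R$. This does not change $R$, and (\ref{eqiso}) holds for the remaining family. The
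assumption of \S \ref{subsecrel} is now satisfied. We treat the degrees $d \leq 3$ in \S \ref{subsub123}, the degree
four in \S \ref{subsub4} and the degree five in \S \ref{subsub5}. Sharpness is checked in \S \ref{subsubsharp}.

\subsubsection{Degrees one, two and three}
\label{subsub123}

We combine (\ref{eqiso}), Proposition \ref{prophodge} and Lemma \ref{lemmakey}.

If $d = 3$, then $\delta (\delta - 1) / 2 \leq N \leq \delta + 5$, so $\delta \leq 5$.

If $d = 2$, then $\epsilon \neq 3$. Thus $\delta (\delta - 1) / 2 + 1 \leq N \leq \delta + 10$, so $\delta \leq 6$.

If $d = 1$, then $\epsilon \notin \{ 3 , 4 \}$. Thus $\delta (\delta + 1) / 2 \leq N \leq \delta + 21$, so
$\delta \leq 7$.

\subsubsection{Degree four}
\label{subsub4}

Here $\kappa = 1$ and $a_0 = 2$, so $K = Z$ and $\Theta = - x - Z$. By Lemma \ref{lemmavanish}, the transpose of
(\ref{eqM2}) says that $Z M^{(2)} \xi = \xi (t) Z t$ for all $\xi \in R^*$. Applying $Z$ to (\ref{eqsym}), we find that
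$$x (D , D') Z t + x (t , D) Z D' + (x + Z) (t , D') Z D$$
is symmetric in $D$ and $D'$. So $Z (t , D') Z D = Z (t , D) Z D'$ for all $t , D , D'$. Hence $Z$ has rank at most one.

Set $R_1 = R_\Z \cap \ker Z$. The lattices $R_\Z$ and $R_1$ are primitive in $\Z^N$. Their images in $(\Z / 2\Z)^N$
therefore have dimension $\delta$ and at least $\delta - 1$ respectively. Let $D \in R_1$ and $D' \in R_\Z$, and let
$k , k'$ be integers given by (\ref{eqint}). They are well defined modulo four and depend additively on $D , D'$. Since
$x (D , D') = - G (D , D') / 2$, we have
$$H \Big( D + \frac{k}{4} H \Big) \Big( D' + \frac{k'}{4} H \Big) = \frac{k k'}{4} - \frac{G (D , D')}{2} \in \Z .$$
Taking $D' = D$ shows that $k$ is even. So the elements of $R_1$ with $k \equiv 0$ modulo four form a subgroup $R_2$ of
index at most two. Its image in $(\Z / 2\Z)^N$ has dimension at least $\delta - 2$. For $D \in R_2$, the above relation
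shows that $G (D , D')$ is even for all $D' \in R_\Z$. The images of $R_2$ and $R_\Z$ are thus orthogonal for the
standard non-degenerate form of $(\Z / 2\Z)^N$. We deduce that $(\delta - 2) + \delta \leq N \leq \delta + 2$, so
$\delta \leq 4$.

\subsubsection{Degree five}
\label{subsub5}

Here $H_3 (X ; \R) = 0$, so $R = \R^N$ and $\delta = N$. Passing to a subfamily, it suffices to derive a contradiction
when $N = 4$. We write bilinear forms as matrices in the standard basis $(e_i)$, with $\delta_{ij}$ the Kronecker
symbol, and set $\partial_i = \partial_{e_i}$. We first compute $x$ and $y$. We then show that no class of lines is
compatible with the result.

\medskip
{\em The form $x$.} Take $D = D' = e_i$ in (\ref{E4}). The only singular term is $- \frac{1}{2} \coth (t_i / 2) M C_i$,
so $M C_i$ vanishes on $\{ t_i = 0 \}$. By symmetry, the entry $M_{ij}$ is divisible by $t_i$ and by $t_j$. In particular
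$M^{(1)}$ is diagonal, with entries $s_i t_i$ for some constants $s_i$. By (\ref{eqM1}), $s_i \, \ell (e_i) = - 1/5$.

Let $\alpha_i = e_i + \frac{k_i}{5} H$ be an integral class given by (\ref{eqint}). Then
$\ell (e_i) = \sum_B n_B (e_i \cdot B)$ lies in $\frac{1}{5} \Z$. Since $\sum_B \langle C_i , C_i \rangle_B = 0$, we
also have
$$s_i = \sum_B \langle C_i , C_i \rangle_B \, (e_i \cdot B) =
\sum_B \langle C_i , C_i \rangle_B \, (\alpha_i \cdot B) \in \Z .$$
Hence $s_i = \pm 1$. Replace the basis vector $e_i$ by $s_i e_i$, and change the coordinates accordingly. This preserves
$G$ and the expression (\ref{eqPhi}). We now have $s_i = 1$ and $\ell (e_i) = - 1/5$. By (\ref{eqM1}) and
(\ref{eqTheta}),
$$x_{ij} = \frac{1}{5} - \delta_{ij} , \qquad \Theta_{ij} = \delta_{ij} - \frac{8}{25} , \qquad
Z_{ij} = \frac{2}{5} - \delta_{ij} , \qquad K_{ij} = \frac{1}{5} - \frac{2}{5} \delta_{ij} .$$

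\medskip
{\em The form $y$.} Write $M^{(2)}_{ij} = t_i w_{ij}$, where $w_{ij}$ is a linear form and $w_{ij} = \nu_{ij} t_j$ for
$j \neq i$. Set $W_i = \sum_j w_{ij}$ and $T = \sum_j t_j$. For $j \neq i$, the $i$-th coordinate of (\ref{eqsym}) with
$\{ D , D' \} = \{ e_i , e_j \}$ reads
$$\frac{1}{5} W_i - w_{ij} + \frac{1}{5} t_i \, \partial_i W_i =
t_i \Big( \frac{1}{5} \partial_j W_i - \partial_j w_{ii} \Big) - t_j + \frac{8}{25} T .$$
The coefficients of $t_k$, $k \notin \{ i , j \}$, show that $\partial_k W_i = 8/5$ for every $k \neq i$. The
coefficients of $t_j$ give $\nu_{ij} = 1$, so that $\partial_j w_{ii} = 3/5$. The coefficients of $t_i$ then give
$\partial_i W_i = \partial_i w_{ii} = 1/10$. Equation (\ref{eqM2}) reads
$$y (t , e_i , e_j) = \frac{2}{5} W_i - w_{ij} + \frac{2}{5} t_j - \frac{1}{5} T$$
for all $i , j$. So, for distinct indices $i , j , k$,
$$y_{ijk} = \frac{11}{25} , \qquad y_{iij} = - \frac{4}{25} , \qquad y_{iii} = \frac{7}{50} .$$

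\medskip
{\em An extremal class.} Let $t$ go to infinity along a generic ray on which all coordinates are negative. Then $\Phi$
tends to $y + \frac{1}{2} \sum_i C_i^{\otimes 3}$, where $C_i$ now denotes the $i$-th coordinate. We still denote by
$\circ$ the limit product, and we set $[\alpha , \beta , \gamma] = (\alpha \circ \beta) \cdot \gamma$. Put
$F_i = e_i + \frac{2}{5} H$. For distinct indices, the values of $x$ and $y$ give
\begin{gather*}
F_i \circ F_i = 0 , \qquad [F_i , F_j , F_k] = 1 , \qquad [F_i , F_j , H] = 1 , \\
[F_i , H , H] = 2 , \qquad [H , H , H] = 5 .
\end{gather*}
There are classes $B$ of degree one with $(n_B , m_B) \neq (0 , 0)$, because $n_0 = 3$. They are finite in number, and
exactly one of them maximizes $t \cdot B$ on our ray. Denote it by $B$ and set $\beta_i = F_i \cdot B$. Divide $S$ by
$e^{t \cdot B}$ and pass to the limit. By Proposition \ref{propeq}, the expression
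$$(\alpha \cdot B) (\alpha' \cdot B) \, n_B \, \gamma + (\gamma \cdot B) \, m_B (\alpha \circ \alpha')$$
is symmetric in $\alpha , \alpha' , \gamma$. Let $B^\perp \subset H^2 (Y ; \R)$ be the annihilator of $B$. The triples
$(\alpha , \alpha' , H)$ and $(\alpha , H , H)$ give
\begin{equation}
\label{eqext}
m_B (\alpha \circ \alpha') = 0 \quad \text{and} \quad m_B (\alpha \circ H) = n_B \, \alpha \qquad
\text{for } \alpha , \alpha' \in B^\perp .
\end{equation}

Assume first that $n_B \neq 0$. For $\alpha , \alpha' , \alpha'' \in B^\perp$, the symmetry of $m_B$ and (\ref{eqext})
give
$$n_B [\alpha , \alpha' , \alpha''] = m_B (\alpha'' \circ H) \cdot (\alpha \circ \alpha') =
m_B (\alpha \circ \alpha') \cdot (\alpha'' \circ H) = 0 .$$
So the cubic form vanishes on $B^\perp$, which contains the classes $F'_i = F_i - \beta_i H$. We have
$$[F'_i , F'_i , F'_i] = \beta_i^2 (6 - 5 \beta_i) , \qquad
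[F'_i , F'_i , F'_j] = \beta_i^2 (2 - 5 \beta_j) - 2 \beta_i (1 - 2 \beta_j) \quad (j \neq i) .$$
By the first equality, every $\beta_i$ is $0$ or $6/5$. If $\beta_i = 6/5$, the second expression equals $12/25$ or
$- 12/5$ according to the value of $\beta_j$. So all the $\beta_i$ vanish, which contradicts $[F_1 , F_2 , F_3] = 1$.

Assume now that $n_B = 0$, so that $m_B \neq 0$. Let $P$ be a non-zero class in the image of $m_B$. By (\ref{eqext}) and
the symmetry of $m_B$, we have $[P , \alpha , \gamma] = 0$ for all $\alpha \in B^\perp$ and all $\gamma$. Thus
$[P , \gamma , \gamma'] = c \, (\gamma \cdot B) (\gamma' \cdot B)$ for some constant $c$. Since $F_i \circ F_i = 0$, we
get $c \beta_i = 0$. Hence $[P , F_i , \gamma] = 0$ for all $i$ and $\gamma$. Write $P = f_0 H + \sum f_k F_k$. Taking
$\gamma = F_j$ shows that $f_0 + f_k + f_{k'} = 0$ for all distinct $k , k' \in \{ 1 , \dots , 4 \}$. So $f_k = - f_0 / 2$
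for every $k$. Taking $\gamma = H$ then gives $2 f_0 - 3 f_0 / 2 = 0$. So $P = 0$, again a contradiction.

Therefore $\delta = N \leq 3$.

\subsubsection{Sharpness}
\label{subsubsharp}

Blow up $\C P^3$ at $8 - d$ general points. The anticanonical model of the resulting threefold is a nodal del Pezzo
threefold of degree $d$, see \cite{Pro}. Its nodes are the images of the lines through two of the points and of the
twisted cubics through six of them. Their number is thus
$$\binom{8-d}{2} + \binom{8-d}{6} = 28 , \; 16 , \; 10 , \; 6 , \; 3 \qquad \text{for } d = 1 , 2 , 3 , 4 , 5 .$$
A nodal Fano threefold can be smoothed \cite{Nam}, and here the smoothing is a del Pezzo threefold of degree $d$. The
vanishing cycles of the nodes are $h + 8 - d$ disjoint Lagrangian spheres in it. By Moser's theorem, every del Pezzo
threefold of degree $d$ contains such a family. By (\ref{eqiso}), this family satisfies at least $8 - d$ independent
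relations. So both bounds are attained. $\square$

\end{document}
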